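# Conjugacy classes in Coxeter groups: linear bounds, contractibility, and cocenters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Marquis proved that conjugate elements of a Coxeter group differ by a sequence of cyclic shifts and $K$-conjugations. We strengthen this in two ways, for all Coxeter groups of finite rank and all twisted classes. First, linearly many cyclic shifts suffice, which is optimal. Second, connectivity improves to contractibility of a natural conjugation complex, at every length level. As a consequence, the cocenter of the Hecke algebra of any such group, with arbitrary invertible parameters, is free on the conjugacy classes.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite. Put $\widetilde W=W\rtimes\operatorname{Aut}(W,S)$ and $\ell(x\delta)=\ell(x)$. A *class* $\mathcal O$ is an orbit of $W$ acting by conjugation on a coset $W\delta$. Let $\mathcal O^{\min}$ be its set of elements of minimal length, and let $\ell(\mathcal O)$ be that length.

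A *cyclic shift* is a move $u\mapsto sus$ with $s\in S$ and $\ell(sus)\le\ell(u)$. A subset $K\subseteq S$ is *spherical* if $W_K$ is finite. If $K$ is spherical and $u$ normalises $W_K$, conjugating $u$ by the longest element of $W_K$ is a *$K$-conjugation*. The *structural conjugation graph* $\mathcal K_{\mathcal O}$ has the cyclic shift classes in $\mathcal O^{\min}$ as vertices, with edges given by $K$-conjugations.

### Known results

Every element can be brought to minimal length by cyclic shifts. This is due to Geck–Pfeiffer and Geck–Kim–Pfeiffer for finite $W$ [GP93, GKP], to He–Nie for affine $W$ [HN14], and to Marquis in general [Ma21].

The main theorem of Marquis's later paper [Ma25, Theorem B, with Proposition A] computes $\mathcal K_{\mathcal O}$. As noted there, it implies:

> **(M)** The graph $\mathcal K_{\mathcal O}$ is connected, and its diameter is bounded in terms of $(W,S)$.

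This controls the number of $K$-conjugations. It does not bound the number of cyclic shifts, for which counting elements gives only an exponential bound in general. Nor does it describe the relations between different sequences of moves. Krammer's cubic conjugacy algorithm [Kr] does not proceed by such moves.

These results give a spanning set, indexed by conjugacy classes, of the cocenter of the Hecke algebra. It is a basis in finite and affine type [GP93, HN14]. He and Schremmer [HS] recently proved that it is a basis for crystallographic $W$ with equal parameters and $\delta=1$, using orbital integrals on Kac–Moody groups.

### New results

**Theorem 1.** *There is a constant $c=c(W,S)$ such that the following hold for every class $\mathcal O$.*

*(a) Every $u\in\mathcal O$ can be brought into $\mathcal O^{\min}$ by at most $c\,\ell(u)$ cyclic shifts.*

*(b) Any two elements of the same vertex of $\mathcal K_{\mathcal O}$ are joined by at most $c\,\ell(\mathcal O)$ cyclic shifts.*

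*(c) Any $v\in\mathcal O^{\min}$ can be reached from any $u\in\mathcal O$ by at most $c\,\ell(u)$ cyclic shifts and at most $c$ $K$-conjugations.*

Part (c) follows at once from (a), (b) and (M). More precisely, every path of length $d$ in Marquis's graph is realised by $d$ $K$-conjugations and at most $c(d+1)\ell(\mathcal O)$ cyclic shifts. In particular, conjugator length in $W$ is at most linear.

The linear order is optimal. In (a) this holds for every infinite $W$, because reflections have unbounded length and a shift lowers length by at most 2. For (b), take $(s_1s_2)^ns_3\in(\mathbb Z/2)^{*3}$, whose cyclic shift class is a cycle of length $2n+1$.

For $w\in\mathcal O$, let $\Delta_n(w)$ be the following simplicial complex. Its vertices are the $x\in W$ with $\ell(x^{-1}wx)\le n$. A set of vertices is a simplex if it lies in one coset $xW_K$ with $K$ spherical. Thus cyclic shifts and $K$-conjugations are edges.

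**Theorem 2.** *For every $n\ge\ell(\mathcal O)$, the complex $\Delta_n(w)$ is contractible.*

Connectedness is implicit in [Ma21, Ma25]. Simple connectivity says that all relations between sequences of moves come from finite parabolic subgroups. This is what the next theorem needs.

Let $\Bbbk$ be a commutative ring. Let $\mathsf a_s\in\Bbbk$ and $\mathsf b_s\in\Bbbk^\times$ depend only on the conjugacy class of $s$ in $W\rtimes\langle\delta\rangle$. Let $H$ be the Hecke algebra with standard basis $(\mathbf T_x)_{x\in W}$ and quadratic relations $\mathbf T_s^2=\mathsf a_s\mathbf T_s+\mathsf b_s$. Let $M=H\delta\subseteq H\rtimes\langle\delta\rangle$, an $H$-bimodule with basis $(\mathbf T_u)_{u\in W\delta}$.

**Theorem 3.** *For each class $\mathcal O\subseteq W\delta$, the image $\mathbf T_{\mathcal O}$ of $\mathbf T_u$ in $M/[H,M]$ is independent of $u\in\mathcal O^{\min}$. The elements $\mathbf T_{\mathcal O}$ form a $\Bbbk$-basis of $M/[H,M]$.*

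This removes the crystallographic, equal-parameter and untwisted hypotheses from the main theorem of [HS].

### Method

We follow linear flows in the Tits cone. The idea of a flow along which length does not increase is due to He and Nie [HN12, HN14]; Marquis carried it to the Davis complex. Our classification of roots, the cone $Q$, and the recurrence argument of Lemma 7 adapt Krammer's study of the axis of an element [Kr].

## 2. Preliminaries

Constants and $O(\cdot)$ depend only on $(W,S)$.

Let $V$ be the geometric representation of $\widetilde W$, with simple roots $\alpha_s$, root set $\Phi$, reflections $r_\alpha$, and invariant form $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. Let $V_J$ be the span of the $\alpha_s$ with $s\in J$. We view elements of $V$ as linear forms on $V^*$, so that $\alpha(wx)=(w^{-1}\alpha)(x)$.

Let $\mathcal T\subseteq V^*$ be the Tits cone and $U$ its interior. *Walls* are the zero sets of roots in $U$. *Chambers* are the closures in $U$ of the components of the complement of the walls. They are the sets $xC_0$ with $x\in W$. A *residue* of type $J$ is a set of chambers $xW_JC_0$. Its walls are those separating two of its chambers, and it is *proper* if $J\neq S$.

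We use the following facts. For (F1)–(F4) see [AB] and [Kr].

**(F1)** $\mathcal T$ and $U$ are convex cones, and the walls are locally finite in $U$. Stabilisers in $W$ of points of $\mathcal T$ are parabolic. The chambers containing a point $q\in U$ form a spherical residue $R_q$, and every spherical residue arises in this way.

**(F2)** Only finitely many positive roots have height below a given bound. Two distinct walls meet if and only if $|B(\alpha,\beta)|<1$, if and only if $r_\alpha r_\beta$ has finite order. The set $\mathcal V=B(\Phi,\Phi)\cap[-1,1]$ is finite. If the radical of $B$ contains a nonzero vector with nonnegative coordinates, then some component of $S$ is affine.

**(F3)** The projection $\operatorname{proj}_RC$ is the unique chamber of the residue $R$ on the same side as $C$ of all walls of $R$. If $wR=R$ and $D=\operatorname{proj}_RC$, then the walls separating $D$ from $wD$ are exactly the walls of $R$ separating $C$ from $wC$.

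**(F4)** If $u\mapsto sus\ne u$ is a cyclic shift, then $\ell(su)<\ell(u)$ or $\ell(us)<\ell(u)$.

**(F5)** ([De, Proposition 5.5], [Kr, §3.1].) Suppose $J$ has no spherical component and $xW_{J'}x^{-1}=W_J$ with $x\in W$. Then $J'=J$ and $x\in W_{J\cup J^\perp}$, where $J^\perp$ is the set of $s\in S\setminus J$ commuting with $J$.

**(F6)** ([Mc, Theorem 1.1].) The spectral radius of an element of $W$ on $V$ is either 1 or at least Lehmer's number $1.176\ldots$

**(F7)** ([He, Corollaries 3.5 and 3.8].) Let $K$ be spherical and let $\mathfrak o\subseteq W\delta$ be an orbit under conjugation by $W_K$. Every element of $\mathfrak o$ can be brought into $\mathfrak o^{\min}$ by cyclic shifts with $s\in K$. Any two elements of $\mathfrak o^{\min}$ are joined by steps $u\mapsto x^{-1}ux$ within $\mathfrak o^{\min}$, where $x\in W_K$ and one of $ux$, $x^{-1}u$ has length $\ell(u)+\ell(x)$.

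### The displacement function

Fix $w\in\mathcal O\subseteq W\delta$. Put $\pi(xC_0)=x^{-1}wx$ and $f(C)=\ell(\pi(C))$. Then $f(C)$ is the number of walls separating $C$ from $wC$. Write $f=\sum_o f_o$, where $f_o$ counts the walls in the $\langle w\rangle$-orbit $o$. For a point $x$ on no wall, $f(x)$ and $f_o(x)$ refer to its chamber.

A chamber is *minimal* if $f(C)=\ell(\mathcal O)$. A gallery is *monotone* if $f$ never increases along it. Under $\pi$, monotone galleries correspond to sequences of cyclic shifts.

If $D$ lies on a shortest gallery from $C$ to $wC$ or to $w^{-1}C$, then
$$f_o(D)\le f_o(C)\quad\text{for all }o.\tag{1}$$
Indeed, let $d_o$ count separating walls in $o$. In the first case,
$$d_o(D,wD)\le d_o(D,wC)+d_o(wC,wD)=d_o(D,wC)+d_o(C,D)=d_o(C,wC).$$
The second case is symmetric.

### Generic points

"Generic" means outside a null set. Let $L_t$ ($t\ge0$) be an analytic family of endomorphisms of $V^*$ with $L_0=1$, such that $\alpha\circ L_t\ne0$ for all $t$ and all roots $\alpha$. Then for generic $x$, no point $L_tx$ lies on two walls. Indeed, the countably many $t$ with $L_t$ singular exclude countably many hyperplanes. The other values exclude countably many one-parameter families of subspaces of codimension two. Such a curve in $U$ therefore traces a gallery.

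## 3. Three kinds of roots

Put $\lambda=1.08$.

**Lemma 1.** *(a) A nonzero limit of scalar multiples of pairwise distinct roots has no zero in $U$.*

*(b) Let $\alpha\neq\beta$ be roots with $B(\alpha,\beta)=\cosh\theta$, where $\theta\ge0$. The forms $\beta-\rho\alpha$, for $e^{-\theta}\le\rho\le e^\theta$, are either all positive on $U$ or all negative on $U$. If $\theta>0$, then $e^\theta\ge\lambda$.*

*(c) If in (b) the form $v=\beta-\alpha$ is positive on $U$, then $-B(v,\cdot)\in\mathcal T$.*

*Proof.* (a) Otherwise the limit takes both signs on a small ball in $U$. So do infinitely many roots, contradicting local finiteness.

(b) The isotropic vectors $\beta-e^{\pm\theta}\alpha$ are the limit directions of the roots $(r_\alpha r_\beta)^n\alpha$. By (a), each has constant sign on $U$. The two signs agree, as one sees on the wall of $\alpha$. Finally, $r_\alpha r_\beta$ has spectral radius $e^{2\theta}$, so (F6) applies.

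(c) Put $\gamma=-\alpha$. Since $\beta>0$ on the wall of $\gamma$, some chamber is positive for both roots. Choose $y\in W$ such that $y\beta$ and $y\gamma$ are positive roots and, subject to this, the height of $yv$ is minimal.

If $\alpha_s\notin\{y\beta,y\gamma\}$, comparison with $sy$ gives $B(yv,\alpha_s)\le0$. Otherwise $B(yv,\alpha_s)=1-\cosh\theta\le0$. So $-B(yv,\cdot)$ lies in the closed fundamental chamber of $\mathcal T$. ∎

By Selberg's lemma, $W$ has a torsion-free subgroup $\Gamma$ of finite index that is normal in $\widetilde W$. The matrices of $\widetilde W$ have entries in the ring of integers of a fixed number field, so their eigenvalues are algebraic units of bounded degree.

Choose a constant $m\geq1$ divisible by $[\widetilde W:\Gamma]$ and by the order of every root of unity among these eigenvalues. Put $N=2m$.

**Lemma 2.** *Let $\alpha$ be a root, and write $a_i=\alpha(w^ix)$ for $x\in U$. After replacing $\alpha$ by $-\alpha$ if necessary, exactly one of the following holds, for all $x\in U$.*

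- *$\alpha$ is **periodic**: $w^m\alpha=\alpha$.*
- *$\alpha$ is **supporting**: $a_i>0$ for large $|i|$, and $a_i+a_j>0$ whenever $i\ne j$ and $i\equiv j \pmod m$.*
- *$\alpha$ is **rising**: $a_i<0$ for $i\ll0$, $a_i>0$ for $i\gg0$, and $a_{i+m}>a_i$ for all $i$.*

*Every root with finite $\langle w\rangle$-orbit is periodic. A rising root is of one of two types:*

- ***tame**: $B(\alpha,w^m\alpha)=1$ and $(w^m-1)^2\alpha=0$;*
- ***expanding**: $B(\alpha,w^k\alpha)>1$ for some $k\in\{m,N\}$, and*
$$a_{i+N}>\rho a_i\quad\text{for all }i\text{ and all }\rho\in[\lambda^{-1},\lambda].\tag{2}$$

*Proof.* If the orbit of $\alpha$ is finite, then $w$ has finite order on its span, and $w^m\alpha=\alpha$ by the choice of $m$.

Otherwise the walls of the roots $w^i\alpha$ are distinct, and a compact segment in $U$ meets only finitely many of them. Apply this to $[x,wx]$ and to $[x,y]$ for $y\in U$. It follows that the sign of $a_i$ stabilises as $i\to-\infty$ and as $i\to+\infty$, with limit signs independent of $x$. We may assume these are $(-,+)$ or $(+,+)$.

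Let $k$ be a positive multiple of $m$ and put $\beta=w^{-k}\alpha$. Then $r_\alpha r_\beta=(r_\alpha w^{-k}r_\alpha)w^k$ is a nontrivial element of $\Gamma$, so $|B(\alpha,\beta)|\ge1$. By Lemma 1(b), either $a_{i+k}-a_i$ (if $B(\alpha,\beta)\ge1$) or $a_{i+k}+a_i$ (if $B(\alpha,\beta)\le-1$) has a nonzero sign independent of $i$ and $x$.

For limit signs $(+,+)$, take $x$ with $a_0<0$. The only possibility is then $a_{i+k}+a_i>0$. For limit signs $(-,+)$, the only possibility is $a_{i+k}>a_i$, with $B(\alpha,\beta)\ge1$.

Let $\alpha$ be rising. If $B(\alpha,w^k\alpha)>1$ for $k=m$ or $k=N$, then Lemma 1(b) and $a_{i+N}>a_{i+m}$ give (2).

Otherwise put $g=w^m$, $\nu=g\alpha-\alpha$ and $E=\operatorname{span}(\nu,g\nu)$. Then $B(E,E)=B(E,\alpha)=0$. The set $\{\mu\in E:\alpha+\mu\in\Phi\}$ contains $0$, $\nu$ and $\nu+g\nu$. It is closed under $(\mu,\mu')\mapsto2\mu'-\mu$, because
$$r_{\alpha+\mu'}(\alpha+\mu)=-(\alpha+2\mu'-\mu).$$
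So it contains $2\mathbb Z\nu+2\mathbb Zg\nu$.

If $\dim E=2$, Lemma 1(a) would say that no nonzero element of $E$ vanishes at a given point of $U$, which is absurd. Hence $g\nu=c\nu$ for a scalar $c$. It is positive because $\nu$ has constant sign on $U$, rational because $\Phi$ is discrete, and an algebraic unit. Thus $c=1$ and $\alpha$ is tame. ∎

We use the same names for the corresponding walls and orbits. For a nonperiodic orbit, $f_o(x)$ is the number of sign changes of the sequence $(a_i)$. Let $r$ be the number of orbits of rising roots. Each contributes at least 1 to $f$, so $r\le\ell(\mathcal O)$.

## 4. Flowing into a convex cone

Define
$$G=\{x\in U:\ \alpha(x)>0\text{ for supporting }\alpha,\ \ \alpha(wx)>\alpha(x)\text{ for expanding }\alpha\},$$
$$Q=\{x\in G:\ \alpha(wx)>\alpha(x)\text{ for tame }\alpha,\ \ \alpha(wx)=\alpha(x)\text{ for periodic }\alpha\}.$$
Both are convex cones, invariant under the centraliser of $w$ in $\widetilde W$.

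**Lemma 3.** *Let $q\in Q$.*

*(a) If a chamber $D$ contains $q$, then $f(D)$ equals $r$ plus the number of periodic walls separating $D$ from $wD$. All these periodic walls contain $q$.*

*(b) If $C$ is a minimal chamber, then $\operatorname{proj}_{R_q}C$ is minimal, and every periodic wall separating $C$ from $wC$ contains $q$. In particular, $q$ lies in a minimal chamber.*

*Proof.* (a) A supporting root, or a periodic root not vanishing at $q$, has the same nonzero sign at $q$ and $wq$. A rising root cannot be positive on the interior of $D$ and negative on that of $wD$, since $\alpha(wq)>\alpha(q)$. So each rising orbit contributes exactly 1.

(b) Put $D=\operatorname{proj}_{R_q}C$. The periodic walls through $q$ form a $w$-stable set, and none separates $C$ from $D$. Such a wall therefore separates $D$ from $wD$ exactly when it separates $C$ from $wC$. By (a), $f(D)\le f(C)$. The inequality is strict if any other periodic wall separates $C$ from $wC$. ∎

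**Lemma 4.** *There is a constant integer $T\ge1$ such that both $e^{Tw}$ and $L:=(1+w/2)^T$ map $U$ into $G$.*

*Proof.* Up to a positive factor, each operator is $\sum_i\kappa_iw^i$, where $\kappa$ is the Poisson distribution of mean $T$ or the binomial distribution with parameters $(T,1/3)$. Both operators preserve the open convex cone $U$.

Both distributions are unimodal. As $T\to\infty$, they have the following properties.

- $\max_i\kappa_i\to0$.
- The mass $\mu_c$ of each congruence class $c$ modulo $N$ is $1/N$ up to an exponentially small error. To see this, evaluate the generating functions $e^{T(\zeta-1)}$ and $((2+\zeta)/3)^T$ at the $N$-th roots of unity.
- Each congruence class contains an $i$ for which $e_i:=\kappa_{i-1}-\kappa_i$ is at least a positive constant times $T^{-3/2}$. Indeed, take $i$ exceeding the mean by between $1$ and $N+1$. Then $\kappa_i\asymp T^{-1/2}$ and $\kappa_{i-1}/\kappa_i\ge1+1/T$.

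Let $x\in U$, $y=\sum_i\kappa_iw^ix$ and $a_i=\alpha(w^ix)$.

Suppose $\alpha$ is supporting. Each congruence class contains at most one $j$ with $a_j\le0$, and the other $a_i$ in that class exceed $|a_j|$. For large $T$ we have $\kappa_j<\mu_c/2$. So each class contributes positively to $\alpha(y)=\sum_i\kappa_ia_i$.

Suppose $\alpha$ is expanding. Then $\alpha(wy)-\alpha(y)=\sum_ie_ia_i$. In the class $c$, let $E^+$ and $-E^-$ be the sums of the positive and the negative $e_i$. We have $E^+-E^-=\mu_{c-1}-\mu_c$, so $E^-/E^+\in[\lambda^{-1},\lambda]$ for large $T$.

By unimodality there is $j\in c$ such that, within $c$, $e_i\le0$ for $i\le j$ and $e_i\ge0$ for $i>j$. Since $(a_i)$ increases along $c$, (2) gives
$$\sum_{i\in c}e_ia_i\ \ge\ E^+a_{j+N}-E^-a_j\ >\ 0.$$
The required size of $T$ depends only on $N$. ∎

The map $L$ is invertible, because $-2$ is not an algebraic unit.

Next we replace the heat semigroup by polynomials of bounded degree. Put $\Theta(\zeta)=1+\zeta+\dots+\zeta^{N-1}$ and $A=\zeta+\zeta^{-1}$. Let $\mathcal A$ be the quotient of $\mathbb R[A]$ by
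$$\zeta^N+\zeta^{-N}-2=(A-2)\,\Theta(\zeta)\Theta(\zeta^{-1})=\prod_{j=0}^{N-1}\Bigl(A-2\cos\frac{2\pi j}N\Bigr).$$
It has a basis consisting of $1$ and the $\zeta^j+\zeta^{-j}$ with $0<j<N$. In this basis, multiplication by $A$ has nonnegative entries.

Let $p_t(\zeta)$ be the expression of $e^{t(A-2)}\in\mathcal A$ in this basis. It is a Laurent polynomial with nonnegative coefficients summing to 1, and $p_0=1$. The eigenvalues of $A$ are real, and the largest, 2, is simple. Hence
$$p_\infty:=\lim_{t\to\infty}p_t=N^{-2}\,\Theta(\zeta)\Theta(\zeta^{-1}).$$

**Lemma 5.** *Let $x\in G$. Then $p_t(w)x\in G$ for all $t$, and $p_\infty(w)x\in Q$. If $x$ is generic, the curve $p_t(w)x$ traces a monotone gallery of length at most $2N^2f(x)$, whose last chamber contains $p_\infty(w)x$.*

*Proof.* The first assertion holds by convexity. The second follows from Lemma 2 and $(w-1)\Theta(w)=w^N-1$.

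Put $a_i(t)=\alpha(w^ip_t(w)x)$. If $\alpha$ is periodic or tame, then $\alpha\circ(w^N+w^{-N}-2)=0$. So $\alpha\circ p_t(w)=\alpha\circ e^{t(w+w^{-1}-2)}\neq0$, and
$$\dot a_i=a_{i-1}+a_{i+1}-2a_i.\tag{3}$$
For supporting and expanding roots, $\alpha\circ p_t(w)\ne0$ because $a_i(t)>0$ for large $i$. Thus the genericity statement of §2 applies.

No supporting wall is crossed. Crossing an expanding wall does not change $f$, since its orbit contributes exactly 1 throughout $G$.

Suppose a periodic or tame wall is crossed. Choose the sign of its root $\alpha$ so that $a_0$ passes from negative to positive. We have $w\alpha\ne\pm\alpha$, since otherwise (3) would prevent $a_0$ from vanishing. By genericity, $a_{\pm1}\ne0$ at the crossing, and (3) gives $a_{-1}+a_1\ge0$ there. So one of $a_{\pm1}$ is positive. The wall therefore separates the chamber $C$ being left from $wC$ or from $w^{-1}C$. By (1), $f$ does not increase.

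The curve lies in the convex hull of the points $w^ix$ with $|i|<N$. A wall meeting this hull separates two consecutive such points, so there are at most $2Nf(x)$ of these walls. Each function $\alpha(p_t(w)x)$ is a nonzero solution of a constant-coefficient equation of order $N$ with real characteristic roots. It therefore has fewer than $N$ zeros. ∎

**Proposition 6.** *(a) The chamber of a generic $x\in G$ is joined to a minimal chamber by a monotone gallery of length $O(f(x)+1)$.*

*(b) Every chamber $C$ is joined to a minimal chamber by a gallery of length $O(f(C)+1)$ along which $f\le f(C)$. The last chamber can be taken to contain a point $p\in Q$ that lies on no rising wall and is a positive combination of interior points of chambers $w^iC$.*

*Proof.* (a) Lemma 5 leads into the residue $R_q$, where $q=p_\infty(w)x$. This residue has bounded size and contains a minimal chamber by Lemma 3(b). By (F7), we can finish with a monotone gallery inside $R_q$, from which we delete loops.

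(b) Take a generic $x\in C$, and let $C^j$ be the chamber of $(1+w/2)^jx$. Then $C^{j+1}$ lies on a shortest gallery from $C^j$ to $wC^j$. By (1), we reach the chamber of $Lx\in G$ in at most $Tf(C)$ steps, with $f\le f(C)$ throughout. Now apply (a), and put $p=p_\infty(w)Lx$. For rising $\alpha$, the form $\alpha\circ p_\infty(w)L$ is nonzero, so generically $\alpha(p)\ne0$. ∎

The gallery in (b) need not be monotone. We deal with this in §7.

## 5. Proof of Theorem 2

Let $X_n\subseteq U$ be the union of the chambers with $f\le n$. These chambers form a locally finite cover of $X_n$ by closed convex polyhedral sets. By (F1), its nerve is $\Delta_n(w)$. By the nerve theorem, it suffices to contract $X_n$.

Let $x\in C$ with $f(C)\le n$, and let $t\ge0$. The chambers on shortest galleries from $C$ to $wC$ form an intersection of half-spaces, so their union contains $x+twx$. By (1), $x+twx\in X_n$. Hence $1+w/2$, and therefore $L$, maps $X_n$ to itself and is homotopic to the identity there.

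For generic $x\in X_n$, Lemmas 4 and 5 give $p_t(w)Lx\in X_n$ for all $t\in[0,\infty]$. Generic points are dense in $X_n$, and $X_n$ is closed in $U$. So the same holds for all $x\in X_n$.

Thus the identity of $X_n$ is homotopic to $p_\infty(w)L$, whose image lies in $Q$. The set $Q$ is convex, and it is contained in $X_n$ by Lemma 3(b). So $X_n$ is contractible. ∎

## 6. Walls crossing an expanding orbit

**Lemma 7.** *There is a constant $N_1$ with the following property. If the wall of $\beta$ meets the wall of $w^n\alpha$ for $N_1$ consecutive values of $n$, then $n\mapsto B(w^n\alpha,\beta)$ is periodic on $\mathbb Z$.*

*Proof.* By Cayley–Hamilton, the sequence satisfies a linear recurrence of order $|S|$ that can be run in both directions. The $N_1$ given terms lie in the finite set $\mathcal V$. If $N_1\ge|\mathcal V|^{|S|}+|S|$, two blocks of $|S|$ consecutive terms coincide. ∎

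For an expanding root $\alpha$, let $\Psi_\alpha$ be the set of roots $\beta$ such that $n\mapsto B(w^n\alpha,\beta)$ is periodic. It is stable under $w$ and $-1$, and it contains all periodic roots.

**Lemma 8.** *Suppose that $\delta$ permutes the components of $S$ transitively, and let $\alpha$ be expanding. Then at least one of the following holds.*

*(i) There is a proper $w$-stable residue whose walls include the walls of all roots in $\Psi_\alpha$.*

*(ii) $\Psi_\alpha$ is the set of periodic roots, and $|\Psi_\alpha|=O(1)$.*

*Proof.* After conjugating $w$, we may assume that the smallest parabolic subgroup containing all $r_{w^n\alpha}$ is a standard subgroup $W_J$. Each component of $J$ carries some $w^n\alpha$, and hence two roots with $B>1$. So no component of $J$ is spherical or affine.

Put $I=J\cup J^\perp$. Since $w$ normalises $W_J$, (F5) gives $\delta(J)=J$ and $w\in W_I\delta$. Thus $R=W_IC_0$ is $w$-stable.

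*Claim.* Let $v\in\operatorname{span}\Psi_\alpha$. If some $p\in\mathcal T$ agrees with $-B(v,\cdot)$ on $V_J$, then $B(v,V_J)=0$.

The sequence $a_i=\alpha(w^ip)=-B(v,w^{-i}\alpha)$ is periodic. By continuity, it satisfies (2) with weak inequalities. Taking $\rho=1$ gives $a_{i+N}=a_i$, and then $\rho=\lambda^{\pm1}$ gives $a_i=0$. So the stabiliser of $p$ contains all $r_{w^n\alpha}$. Being parabolic, it contains $W_J$. This proves the claim.

Let $\beta\in\Psi_\alpha$ be a positive root outside $V_J$. The orbit $W_J\beta$ consists of positive roots. Choose $y\in W_J$ minimising the height of $y\beta$. Then $B(y\beta,\alpha_s)\le0$ for all $s\in J$, so $-B(y\beta,\cdot)$ agrees on $V_J$ with a point $p_0$ of the closed fundamental chamber of $\mathcal T$.

The claim, applied with $p=y^{-1}p_0$, shows that $r_\beta$ centralises $W_J$. By (F5), $r_\beta\in W_I$. Hence all walls of $\Psi_\alpha$ are walls of $R$. If $I\ne S$, this is (i).

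If $I=S$, transitivity forces $J=S$. Suppose $\beta\ne\gamma$ lie in $\Psi_\alpha$ and $B(\beta,\gamma)\ge1$. By Lemma 1 and the claim, one of $\pm(\beta-\gamma)$ is positive on $U$ and lies in the radical of $B$. Its coordinates are nonnegative, so (F2) gives an affine component, a contradiction.

Since $\Psi_\alpha=-\Psi_\alpha$, it follows that $B(\beta,\gamma)\in\mathcal V\setminus\{1\}$ for all distinct $\beta,\gamma\in\Psi_\alpha$. Consider the polynomials
$$v\longmapsto\prod_{c\in\mathcal V\setminus\{1\}}\bigl(B(v,\beta)-c\bigr),\qquad\beta\in\Psi_\alpha .$$
Evaluating them on $\Psi_\alpha$ shows that they are linearly independent, and they have bounded degree. So $|\Psi_\alpha|=O(1)$. A finite $w$-stable set of roots consists of periodic roots, which gives (ii). ∎

## 7. Proof of Theorem 1(a)

Take $w=u$, and assume $\ell:=\ell(u)\ge1$. We use induction on $|S|$. The $\delta$-orbits of components can be treated separately, so we assume there is only one.

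Choose a generic $x\in C_0$ and put $x_t=e^{tw}x$ for $0\le t\le T$. For a root $\alpha$, write
$$a_i(t)=\alpha(w^ix_t)=\sum_{k\ge0}a_{i+k}(0)\frac{t^k}{k!},\qquad\text{so that}\quad\dot a_i=a_{i+1}.$$

**Step 1: the gallery is monotone.** If $w\alpha=\pm\alpha$, then $a_0$ never vanishes. Otherwise genericity gives $\dot a_0=a_1\ne0$ at each zero of $a_0$. So every wall crossed separates the chamber $C$ being left from $wC$. By (1), each $f_o$ is nonincreasing. In particular, no wall of an orbit with $f_o(x)=0$ is crossed.

**Step 2: each wall is crossed at most $NT$ times.** Let $\partial=d/dt$. By Lemma 2, $(\partial^N-1)a_0$ is zero for periodic $\alpha$ and positive for rising $\alpha$. For supporting $\alpha$, $(\partial^N+1)a_0$ is positive.

On an interval of length 1, each of $\partial^N\pm1$ is a product of $N$ real operators of the form $\partial-h(t)$. This is because each quadratic factor $(\partial-\cos\theta)^2+\sin^2\theta$ has a solution without zeros there. By Rolle's theorem, $\partial-h$ lowers the number of zeros by at most one. Also, a nonzero function killed by $\partial-h$ has no zeros. So $a_0$ has at most $N$ zeros on the interval.

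**Step 3: locality.** Choose a constant integer $N_2\ge T+2N$ such that, for each congruence class $c$ modulo $N$,
$$\sum_{k\in c,\ k\ge0}(k-N_2)\frac{t^k}{k!}\le0\qquad(0\le t\le T).\tag{4}$$
This is possible because the weighted mean of $k$ over $c$ extends continuously to $t=0$. Put $Y(y)=\{w^jy:|j|\le N_2\}$.

Call a root $\beta$ *bad at $y$* if either

- $\beta$ is supporting and $\beta(y)<0$, or
- $\beta$ is rising and $\beta(y)>0>\beta(wy)$.

A root that is bad at $y$ takes both signs on $Y(y)$. We claim that
$$\text{a root that is bad at }x_t\text{ also takes both signs on }Y(x).\tag{5}$$

Write $b_k=\beta(w^kx)$. First let $\beta$ be supporting. Some congruence class contributes negatively to $\sum_k b_kt^k/k!$, and it contains exactly one $k\geq0$ with $b_k<0$. If $k\ge T+N$, the term of index $k-N$ would outweigh this one. So $k<T+N$, and $b_k<0<b_{k+N}$ proves (5).

Now let $\beta$ be rising. If it were positive on $Y(x)$, then $b_k>0$ for all $k\ge0$, so $\beta(wx_t)>0$. Suppose it were negative on $Y(x)$. Let $k_c$ be the largest index in $c$ not exceeding $N_2$. For $k\in c$ we have $(k-N_2)b_k\ge(k-N_2)b_{k_c}$, and $b_{k_c}<0$. So (4) gives
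$$t\,\beta(wx_t)-N_2\,\beta(x_t)=\sum_{k\ge0}(k-N_2)b_k\frac{t^k}{k!}\ge0.$$
Both conclusions contradict badness. This proves (5).

**Step 4: stopping the flow.** In each rising orbit, choose the root $\alpha$ with $a_0(0)>0$ and $a_i(0)<0$ for all $i<0$. Put $N_3=N_1+3N_2$.

If none of the corresponding functions $a_{-N_3}$ vanishes on $[0,T]$, put $t_1=T$. Otherwise let $t_1<T$ be a time just after the first such zero and before the next crossing. In each orbit $o$, only $O(f_o(x))$ walls are crossed up to time $t_1$. By Step 1 we may assume $f_o(x)\geq1$, and there are three cases.

- A periodic orbit has at most $N$ walls.
- In a supporting orbit, a crossed wall has a root that is bad at some time. By (5), there are at most $2N_2f_o(x)$ such walls.
- In a rising orbit, let $j$ be the last index with $a_j(0)<0$. The $a_i$ with $i>j$ stay positive. Any $N$ consecutive indices in $[0,j]$ carry both signs at time 0, so $j+1\le2Nf_o(x)$. For $i<-N_3$, a first zero of $a_i$ requires $a_{i+1}=\dot a_i>0$, so it is preceded by a zero of $a_{i+1}$. By induction, these $a_i$ do not vanish up to time $t_1$. So at most $N_3+2Nf_o(x)$ walls are crossed.

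By Step 2, we reach the chamber $C'$ of $x_{t_1}$ by a monotone gallery of length $O(\ell)$. If $t_1=T$, then $x_{t_1}$ is a generic point of $G$ by Lemma 4, and Proposition 6(a) finishes the proof.

**Step 5: an early stop.** Suppose the flow was stopped by $\alpha$, so that $a_{-N_3}(t_1)>0$.

The root $\alpha$ is not tame. Otherwise, on each congruence class, $a_i(0)$ would be given by an increasing affine function of $i$ that is negative on $(-\infty,-N]$. By (4) and $N_2-N_3\le-N$, each class would contribute negatively to $a_{-N_3}(t_1)$. So $\alpha$ is expanding.

For $i<-N_2$, the root $w^{-i}\alpha$ is negative on $Y(x)$, so by (5) it is not bad at $x_{t_1}$. Starting from $i=-N_3$, we deduce that $a_i(t_1)>0$ for $-N_3\le i\le-N_2$. Consequently, for $2N_2\le n\le2N_2+N_1$, the root $w^n\alpha$ is negative on $Y(x)$ and positive on $Y(x_{t_1})$.

Let $\beta$ be bad at $x_{t_1}$. By (5), its wall meets the convex hulls of both $Y(x)$ and $Y(x_{t_1})$. It therefore meets the walls of all these $w^n\alpha$. By Lemma 7,
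$$\text{every root that is bad at }x_{t_1}\text{ lies in }\Psi_\alpha.\tag{6}$$
We now apply Lemma 8.

*In case (i),* let $R$ be the residue given there. We claim that $C'\in R$. Otherwise take a wall separating $C'$ from $\operatorname{proj}_RC'$. It is not a wall of $R$, so it has a root $\beta$ that is negative at $x_{t_1}$ and positive on the interiors of all chambers of $R$. As $R$ is $w$-stable, $\beta$ is periodic or supporting. In either case $\beta\in\Psi_\alpha$, using (6) in the second. This contradicts (i).

So $\pi(C')\in W_I\delta$, where $I\subsetneq S$ is the $\delta$-stable type of $R$. By induction, a monotone gallery of length $O(\ell)$ leads to a chamber minimising $f$ on $R$. By (F3), this chamber is minimal.

*In case (ii),* (6) shows that no root is bad at $x_{t_1}$. Hence
$$f(C')\le r+|\Psi_\alpha|\le\ell(\mathcal O)+O(1).$$
If $C'$ is not minimal, follow the gallery of Proposition 6(b) until $f$ first drops. This initial part is monotone and has length $O(\ell)$. After $O(1)$ repetitions we reach a minimal chamber. ∎

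## 8. Proof of Theorem 1(b)

Let $u,v\in\mathcal O^{\min}$ be joined by cyclic shifts. Take $w=u=u'\delta$ with $u'\in W$, and assume $\ell:=\ell(u)\ge1$.

**Reduction.** Let $J$ be the smallest $\delta$-stable subset of $S$ with $u'\in W_J$. By (F4), all nontrivial shifts in the sequence use letters of $J$. So we may assume that $J=S$ and, as before, that $\delta$ permutes the components transitively.

Then *$w$ stabilises no proper residue.* Indeed, let $wR=R$. By (F3) and the minimality of $C_0$, all walls separating $C_0$ from $wC_0$ are walls of $R$. So the stabiliser $P$ of $R$ in $W$ contains their reflections, and hence every letter of a reduced word for $u'$. Since $w$ normalises $P$, so does $\delta$. Thus $P=W$.

**Moving to $Q$.** Call a periodic wall a *barrier* if it does not contain $Q$. By Lemma 3(b), no barrier separates a minimal chamber $E$ from $wE$, nor therefore from any $w^iE$. By (F4), the nontrivial shifts from $u$ to $v$ give a gallery of minimal chambers that crosses no barrier. It runs from $C_0$ to a chamber $D$ with $\pi(D)=v$.

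Apply Proposition 6(b) to $C_0$ and to $D$. We obtain galleries of minimal chambers, of length $O(\ell)$, ending at chambers $C'\ni p$ and $D'\ni q$ with $p,q\in Q$. The points $p$ and $q$ lie strictly on the same side of every barrier and every supporting wall, and they lie on no rising wall. So the walls through either point are exactly the walls containing $Q$.

*Claim.* There is $z\in W$, commuting with $w$ and fixing all periodic roots, such that only $O(\ell)$ walls separate $p$ from $zq$.

Assume the claim. Project the gallery from $C'$ through $C_0$ and $D$ to $D'$ onto $R_p$, and delete loops. By Lemma 3(b), this gives a gallery of minimal chambers, of length $O(1)$, from $C'$ to $E=\operatorname{proj}_{R_p}D'$.

No periodic wall separates $E$ from $zD'$, so their distance is $O(\ell)$. Take a generic segment joining interior points of $E$ and $zD'$ that are sufficiently close to $p$ and $zq$. It traces a shortest gallery whose chambers all meet $[p,zq]\subseteq Q$. This gallery crosses no periodic wall, so $f$ is constant along it by Lemma 3(a). Since $\pi(zD')=\pi(D')$, we have joined $u$ to $v$ by $O(\ell)$ cyclic shifts.

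**Proof of the claim.** Only rising walls can separate $p$ from $q$. If there are no rising roots, take $z=1$.

*Suppose there is an expanding root $\alpha$.* By the reduction, Lemma 8(ii) holds. For rising $\beta$, let $n_\beta(p)$ be the least $i$ with $\beta(w^ip)>0$. The orbit of $\beta$ contains exactly $|n_\beta(p)-n_\beta(q)|$ walls separating $p$ from $q$.

Choose $\alpha$ within its orbit, and choose $z\in\langle w^N\rangle\subseteq W$, so that $n_\alpha(p)=0$ and $|n_\alpha(zq)|\le N$. The wall of $\alpha$ then meets the convex hulls of both sets
$$\{w^jp:|j|\le N+1\}\quad\text{and}\quad\{w^jzq:|j|\le N+1\}.$$
Suppose that $|n_\beta(p)-n_\beta(zq)|\ge N_1+2N+2$ for some rising $\beta$. Then $N_1$ consecutive roots $w^n\beta$ separate these hulls, so their walls meet the wall of $\alpha$. Lemma 7 gives $\beta\in\Psi_\alpha$, contradicting Lemma 8(ii). Hence at most $r(N_1+2N+2)=O(\ell)$ walls separate $p$ from $zq$.

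*Suppose instead that there is a tame root $\alpha$.* The vector
$$\nu=\sum_{i=0}^{m-1}w^i(w^{-m}\alpha-\alpha)$$
is fixed by $w$ and is positive on $U$. By Lemma 1(c), $-B(\nu,\cdot)$ is a $w$-fixed point of $\mathcal T$. The chambers whose closure in $V^*$ contains it form a $w$-stable residue, so this point is 0. By (F2) and transitivity, all components of $S$ are affine.

We can therefore use the Euclidean realisation of $W$, with translation lattice $\Lambda\subseteq W$. Let $\bar w$ be the linear part of $w$, and let $\xi$ be a vector from a point of the alcove $D'$ to a point of the alcove $C'$. Both points are displaced by $O(\ell)$ under $w$, so $(\bar w-1)\xi=O(\ell)$.

A power of $w$ is a translation, so every wall parallel to a periodic wall is periodic. Among periodic walls, only the $O(1)$ walls through $p$ can separate $C'$ from $D'$. Hence the component of $\xi$ normal to any periodic wall is $O(1)$.

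Let $F$ be the subspace of vectors fixed by $\bar w$ and parallel to all periodic walls. Its defining linear system is rational with respect to $\Lambda$, and only finitely many such systems arise as $w$ varies. So $\xi$ lies within $O(\ell)$ of $F$, and hence within $O(\ell)$ of a vector in $\Lambda\cap F$. Translation by that vector is the required $z$. ∎

This completes the proof of Theorem 1.

## 9. Proof of Theorem 3

Forming $M/[H,M]$ commutes with base change. So we may take $\Bbbk=\mathbb Z[\mathsf a_s,\mathsf b_s^{\pm1}]$, with one pair of indeterminates for each conjugacy class of generators. Let $M_n$ be the span of the $\mathbf T_u$ with $\ell(u)\le n$, and let $H_K$ be the subalgebra spanned by the $\mathbf T_x$ with $x\in W_K$.

### The local basis

Fix a spherical $K$ and work modulo $[H_K,M]$. Each step $u\mapsto x^{-1}ux$ in (F7) conjugates $\mathbf T_u$ by a unit of $H_K$. So for each $W_K$-orbit $\mathfrak o$, all $\mathbf T_u$ with $u\in\mathfrak o^{\min}$ have the same image $\mathbf T_{\mathfrak o}$.

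Likewise, a length-preserving shift by $s\in K$ does not change the image of $\mathbf T_u$. If $\ell(sus)<\ell(u)$, then
$$\mathbf T_u=\mathbf T_s\mathbf T_{sus}\mathbf T_s\equiv\mathbf T_s^2\mathbf T_{sus}=\mathsf a_s\mathbf T_{us}+\mathsf b_s\mathbf T_{sus}.\tag{7}$$
By (F7), if $u$ is not minimal in its $W_K$-orbit, then $\mathbf T_u\in M_{\ell(u)-1}+[H_K,M]$. So the image of $M_n$ is spanned by the $\mathbf T_{\mathfrak o}$ with $\ell(\mathfrak o)\le n$.

The $\mathbf T_{\mathfrak o}$ are linearly independent. Indeed, $H_K$ is a symmetric algebra with dual bases $(\mathbf T_x)$ and $(\mathsf b_x^{-1}\mathbf T_{x^{-1}})$, where $\mathsf b_x$ is the product of the $\mathsf b_s$ along a reduced word [GP00, §8.1]. So the map
$$\Omega(h)=\sum_{x\in W_K}\mathsf b_x^{-1}\mathbf T_x\,h\,\mathbf T_{x^{-1}}$$
vanishes on $[H_K,M]$. At $\mathsf a_s=0$ and $\mathsf b_s=1$, the element $\Omega(\mathbf T_{\mathfrak o})$ specialises to a positive multiple of $\sum_{u\in\mathfrak o}u$. These sums are independent. A minor with nonzero specialisation is nonzero, so the $\Omega(\mathbf T_{\mathfrak o})$ are independent too.

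### Spanning

Connectedness of $\Delta_{\ell(\mathcal O)}(w)$ now shows that $\mathbf T_{\mathcal O}$ is well defined. Theorem 1(a) and (7) show that these elements span $M/[H,M]$.

### Independence

Given arbitrary values $c_{\mathcal O}\in\Bbbk$, we construct a linear form $\tau$ on $M$ that kills $[H,M]$ and satisfies $\tau(\mathbf T_u)=c_{\mathcal O}$ for $u\in\mathcal O^{\min}$. This will prove independence.

Call a linear form on $M_n$ *admissible* if it kills $M_n\cap[H_K,M]$ for every spherical $K$. Starting from $M_{-1}=0$, suppose that an admissible $\tau$ has been constructed on $M_{n-1}$.

Let $\ell(u)=n$, with $u$ not minimal in its $W_K$-orbit. Choose $h\in M_{n-1}$ congruent to $\mathbf T_u$ modulo $[H_K,M]$, and put $\tau_K(u)=\tau(h)$. This does not depend on $h$, and it is unchanged when $K$ is enlarged to another spherical set.

By the local basis, an extension of $\tau$ to $M_n$ is admissible as soon as the following hold for every spherical $K$:

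1. $\tau(\mathbf T_u)=\tau_K(u)$ whenever $\ell(u)=n$ and $u$ is not minimal in its $W_K$-orbit.
2. $\tau(\mathbf T_u)$ is constant on $\mathfrak o^{\min}$ for each $W_K$-orbit $\mathfrak o$ with $\ell(\mathfrak o)=n$.

These conditions involve one class $\mathcal O$ at a time. If $\ell(\mathcal O)=n$, use the constant value $c_{\mathcal O}$.

Suppose $\ell(\mathcal O)<n$. Fix $w\in\mathcal O$ and identify the vertices of $\Delta_n(w)$ with chambers. For a spherical residue $R$ of type $K$, define a function on the vertices lying in $R$ by
$$\phi_R(C)=\begin{cases}\tau_K(\pi(C))&\text{if }f(C)=n>\min_Rf,\\0&\text{otherwise.}\end{cases}$$

If $R\subseteq R'$ are spherical residues, then $\phi_{R'}-\phi_R$ is constant on the vertices in $R$. Indeed, if $\min_Rf<n$, the two functions agree. If $\min_Rf=n$, the elements $\mathbf T_{\pi(C)}$ for these vertices are congruent modulo $[H_K,M]$, so both functions are constant.

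A nonempty intersection of residues is a residue. So for an edge $(C,D)$, the difference $\phi_R(D)-\phi_R(C)$ does not depend on the spherical residue $R$ containing it. These differences form a 1-cocycle on $\Delta_n(w)$, because every triangle lies in one spherical residue.

By Theorem 2, this cocycle is the coboundary of a function $\phi$ on the vertices, unique up to an additive constant. The cocycle vanishes on $\Delta_{n-1}(w)$, which is nonempty and connected. We normalise $\phi$ to vanish there.

By uniqueness, $\phi$ is invariant under the centraliser of $w$ in $W$. We may therefore define
$$\tau(\mathbf T_{\pi(C)})=\phi(C)\qquad\text{for }f(C)=n.$$
On the vertices of each spherical residue $R$, the function $\phi-\phi_R$ is constant. This gives condition 2. If $\min_Rf<n$, the constant is zero, which gives condition 1.

By induction we obtain a form $\tau$ on $M$ that has the prescribed values and kills every $[\mathbf T_s,M]$. Since the $\mathbf T_s$ generate $H$, these submodules span $[H,M]$. ∎

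## References

[AB] P. Abramenko and K. S. Brown, *Buildings: Theory and Applications*, Springer, 2008.

[De] V. Deodhar, On the root system of a Coxeter group, *Comm. Algebra* 10 (1982).

[GKP] M. Geck, S. Kim and G. Pfeiffer, Minimal length elements in twisted conjugacy classes of finite Coxeter groups, *J. Algebra* 229 (2000).

[GP93] M. Geck and G. Pfeiffer, On the irreducible characters of Hecke algebras, *Adv. Math.* 102 (1993).

[GP00] M. Geck and G. Pfeiffer, *Characters of Finite Coxeter Groups and Iwahori–Hecke Algebras*, Oxford University Press, 2000.

[He] X. He, Minimal length elements in some double cosets of Coxeter groups, *Adv. Math.* 215 (2007); arXiv:math/0611055.

[HN12] X. He and S. Nie, Minimal length elements of finite Coxeter groups, *Duke Math. J.* 161 (2012).

[HN14] X. He and S. Nie, Minimal length elements of extended affine Weyl groups, *Compos. Math.* 150 (2014).

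[HS] X. He and F. Schremmer, Cocenter of Hecke algebras of Kac–Moody groups, arXiv:2609.12385.

[Kr] D. Krammer, The conjugacy problem for Coxeter groups, *Groups Geom. Dyn.* 3 (2009), 71–171.

[Ma21] T. Marquis, Cyclically reduced elements in Coxeter groups, *Ann. Sci. Éc. Norm. Supér.* 54 (2021); arXiv:1812.02543.

[Ma25] T. Marquis, *Structure of conjugacy classes in Coxeter groups*, Astérisque (2025); arXiv:2012.11015.

[Mc] C. T. McMullen, Coxeter groups, Salem numbers and the Hilbert metric, *Publ. Math. IHÉS* 95 (2002).
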